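# Growth of conjugacy classes in Coxeter groups, and the Kellerhals–Perren conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conjugacy class in a Coxeter group of finite rank has a rational growth series. If the group is irreducible and neither finite nor affine, we show that the number of elements of length $n$ is asymptotic to $\kappa\omega^n$. In that case, each nontrivial conjugacy class has on the order of $\omega^{n/2}$ elements of length at most $n$. Consequently, the growth rate of every Coxeter group of exponential growth is a Perron number, as Kellerhals and Perren conjectured for cocompact hyperbolic Coxeter groups.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. For $X\subseteq W$ put $X(q)=\sum_{x\in X}q^{\ell(x)}$. Let $\sigma_n$ be the number of elements of length $n$, let $B_n$ be the ball of radius $n$, and let $\omega=\lim\sigma_n^{1/n}$ be the growth rate. The series $W(q)$ is classically known to be rational.

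### Previous results

*Rationality.* Stembridge asked whether the set of reflections has a rational series (see [Br]), and de Man [dM1] proved that it does. Recently de Man [dM2] extended this to conjugacy classes of involutions and twisted involutions. For arbitrary classes, rationality is known in affine type, where $W$ is virtually abelian [EL].

*Growth rates.* A *Perron number* is a real algebraic integer greater than $1$ whose other conjugates have strictly smaller modulus. Kellerhals and Perren [KP] conjectured that $\omega$ is a Perron number for every cocompact hyperbolic Coxeter group. The Perron property is known:

- for finite covolume in dimensions 2 and 3 [Fl, Pa, Yu];
- for cocompact groups in dimension 4 with at most six generators [KP];
- for Coxeter diagrams with at least three vertices and a spanning tree labelled $\infty$ (Kolpakov–Talambutsa [KT]).

*Sizes of classes.* Parkkonen and Paulin [PP] asked how fast a conjugacy class grows. They showed that an infinite class in a word-hyperbolic group has half the growth exponent of the group. See [ACT] for classes of certain contracting elements and [DE] for affine Coxeter groups.

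### New results

**Theorem A.** For every conjugacy class $C$ of every Coxeter group of finite rank, $C(q)$ is a rational function.

There are finitely many classes of elements of finite order. So the elements of any given finite order also have a rational series.

**Theorem B.** Suppose $W$ is irreducible and neither finite nor affine. Then $1/\omega$ is the only pole of $W(q)$ of modulus at most $1/\omega$, and $\sigma_n\sim\kappa\omega^n$ for some $\kappa>0$. The growth rate of every finite-rank Coxeter system of exponential growth is a Perron number.

**Theorem C.** Suppose $W$ is irreducible and neither finite nor affine, and let $C\ne\{1\}$ be a conjugacy class. Then $|C\cap B_n|/\omega^{n/2}$ lies between two positive constants for all large $n$.

We do not treat twisted classes or the finer predictions about poles made in [KP]. The proof of Theorem A uses compactness and gives no bound on degrees.

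### Method

We start from the way Marberg and White [MW], following Lusztig [Lu], sum over involutions. They first write an involution as $uy_0u^{-1}$, with length $2\ell(u)+\ell(y_0)$. In affine type $A$, they then parametrize the remaining double coset representatives by lattice points. Length is piecewise linear in these parameters, so the sum becomes a sum of geometric series.

We carry out both steps for arbitrary elements of arbitrary Coxeter groups. The main new fact is Theorem 4.1: what remains after the conjugators are stripped off is always governed by the translation lattices of finitely many affine parabolic subgroups.

The size of a class is then controlled by the number of conjugators $u$, which Theorem B determines. Its proof combines length-additive factorizations with Kesten's pattern-switching argument for self-avoiding walks [Ke].

## 2. Walls and chains

See [Hu, Da] for background. Put $d(x,y)=\ell(x^{-1}y)$. A product $a\cdot b\cdots$ is *reduced* if the lengths add. We write $x\le y$ if $y=x\cdot b$ is reduced for some $b$.

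A root $\alpha$ of the standard geometric representation defines a *half-space*
$$\mathfrak h_\alpha=\{x\in W:x^{-1}\alpha<0\},\qquad g\mathfrak h_\alpha=\mathfrak h_{g\alpha}.$$
We call it *positive* if $\alpha>0$, that is, if $1\notin\mathfrak h_\alpha$. Its *wall* $\partial\mathfrak h_\alpha$ is the partition of $W$ into $\mathfrak h_{\alpha}$ and $\mathfrak h_{-\alpha}$. We identify this wall with the reflection in $\alpha$.

Let $N(x,y)$ be the set of walls separating $x$ from $y$, and put $N(x)=N(1,x)$. Then $|N(x,y)|=d(x,y)$, and $x\le y$ if and only if $N(x)\subseteq N(y)$.

Two walls *cross* if all four intersections of their half-spaces are nonempty. This happens exactly when their roots satisfy $|(\alpha,\beta)|<1$. Two distinct walls that do not cross generate an infinite dihedral group.

A wall lies in the parabolic subgroup $gW_Jg^{-1}$ if and only if it separates two points of $gW_J$. Hence a parabolic subgroup containing the walls of two nested half-spaces contains every wall between them. We write $\mathrm{Pc}$ for parabolic closure, and $J^\perp$ for the set of elements of $S\setminus J$ commuting with all of $J$.

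We use four published results.

**(F1)** [BH, Fu] For each $m$, only finitely many positive half-spaces are contained in at most $m$ positive half-spaces.

**(F2)** [CM, Lemma 2.6] There is a finite-index normal subgroup $W_0$ such that, for $g\in W_0$ and any half-space $\mathfrak h$, either $g\mathfrak h=\mathfrak h$ or their walls are distinct and do not cross. In particular, every family of pairwise crossing walls is finite.

**(F3)** [De; Kr, §3] If $W_J$ is infinite and irreducible, its centralizer is $W_{J^\perp}$, its normalizer is $W_J\times W_{J^\perp}$, and it is conjugate to no other standard parabolic subgroup. In particular, it commutes with none of its conjugates.

**(F4)** (Grid Lemma of Caprace and Przytycki [CM, Lemma 2.8]) There is a constant $N_0$ with the following property. Let $\mathfrak h_0\supsetneq\dots\supsetneq\mathfrak h_m$ and $\mathfrak k_0\supsetneq\dots\supsetneq\mathfrak k_n$, with $m,n>2N_0$, and suppose each $\partial\mathfrak h_i$ crosses each $\partial\mathfrak k_j$. Put $Q=\mathrm{Pc}(\partial\mathfrak k_0,\dots,\partial\mathfrak k_n)$. Then one of the following holds:

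- $Q=\mathrm{Pc}(\partial\mathfrak h_0,\dots,\partial\mathfrak h_m)$, and this group is irreducible affine;
- $Q$ commutes with $\mathrm{Pc}(\partial\mathfrak h_{N_0},\dots,\partial\mathfrak h_{m-N_0})$.

A *chain* is an infinite sequence of half-spaces $\mathfrak h_1\supsetneq\mathfrak h_2\supsetneq\cdots$. Its intersection is empty. The groups $\mathrm{Pc}(\partial\mathfrak h_j:j\ge i)$ decrease with $i$, so they stabilize at a parabolic subgroup $P(\mathfrak h)$. This subgroup is infinite, nonabelian and irreducible [CM, Lemma 2.2].

Two chains are *compatible* if every term of one meets every term of the other. They are *equivalent* if every term of each contains a term of the other.

**Lemma 2.1.**
(a) Every infinite family of pairwise intersecting positive half-spaces contains a chain.

(b) Let $\mathfrak k_1,\mathfrak k_2,\dots$ be distinct positive half-spaces. After passing to a subsequence, there is a chain of positive half-spaces $(\mathfrak h_i)$ such that, for each $i$, we have $\mathfrak k_n\subseteq\mathfrak h_i$ for all large $n$.

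*Proof.* (a) Any two members are nested or have crossing walls. Ramsey's theorem and (F2) give an infinite totally ordered subfamily. It is a chain, since a half-space lies in only finitely many positive half-spaces.

(b) Pass to a subsequence along which, for each $\mathfrak h$, the truth of "$\mathfrak k_n\subseteq\mathfrak h$" is eventually constant. Let $\mathcal U$ be the set of positive $\mathfrak h$ for which it is eventually true.

Fix $m$. By (F1), for large $n$ at least $m$ positive half-spaces contain $\mathfrak k_n$. List them so that each comes after all those containing it. The first $m$ belong to the finite set given by (F1), which does not depend on $n$. Hence $|\mathcal U|\ge m$. So $\mathcal U$ is infinite, and (a) applies. ∎

**Lemma 2.2.** If the chains $(\mathfrak h_i)$ and $(\mathfrak k_j)$ are compatible, then $P(\mathfrak h)$ and $P(\mathfrak k)$ are equal or commute. If they are equal and not affine, the chains are equivalent.

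*Proof.* Drop initial terms so that all terms are positive and the walls lie in $P(\mathfrak h)$ and $P(\mathfrak k)$ respectively. If the chains are equivalent, almost every wall of each lies between two walls of the other, so $P(\mathfrak h)=P(\mathfrak k)$.

Otherwise, by symmetry and after dropping more terms, no $\mathfrak h_i$ contains any $\mathfrak k_j$. For fixed $i$ and large $j$ we also have $\mathfrak h_i\not\subseteq\mathfrak k_j$, so the two walls cross.

Choose a long block of $(\mathfrak h_i)$ whose walls have parabolic closure $P(\mathfrak h)$ even after $N_0$ terms are removed from each end. Then choose a long block of $(\mathfrak k_j)$ with parabolic closure $P(\mathfrak k)$, all of whose walls cross those of the first block. By (F4), the two groups are equal and affine, or they commute. Being nonabelian, they cannot both be equal and commute. ∎

The coefficients of positive roots lie in the semiring generated by $1$ and the numbers $\sin(k\pi/m)/\sin(\pi/m)\ge1$, where $0<k<m$ and $m$ is a finite Coxeter label. This follows from the rank-two induction in [Hu, §5.4]. So every nonzero coefficient is at least $1$, and only finitely many values occur below any bound.

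The *descent walls* of $x$ are the walls $xsx^{-1}$ with $s\in S$ and $xs<x$.

**Lemma 2.3.** Only finitely many elements have all their descent walls in a given finite set.

*Proof.* For such an $x$, each root $x\alpha_s$ is positive or lies in a fixed finite set. So the matrix entries of $x$, in the basis of simple roots, lie in a fixed well-ordered subset of $\mathbb R$.

If there were infinitely many such elements, Dickson's lemma would give two, $x$ and $x'$, with $\ell(x)<\ell(x')$ and every entry of $x$ at most the corresponding entry of $x'$. Every positive root made negative by $x'$ would then be made negative by $x$. This gives $\ell(x')\le\ell(x)$, a contradiction. ∎

**Lemma 2.4.** Let $W_J$ be irreducible affine. There is a constant $M$ such that, if $\mathfrak h$ is positive and $\partial\mathfrak h\notin W_J\times W_{J^\perp}$, then any two points of $\mathfrak h$ are separated by at most $M$ walls of $W_J$.

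*Proof.* Let $\delta$ be a positive combination of the $\alpha_s$, $s\in J$, that is orthogonal to all of them. Then $(\alpha_s,\delta)$ is zero for $s\in J\cup J^\perp$ and negative otherwise.

Write $\mathfrak h=\mathfrak h_\gamma$. The positive root $\gamma$ has a coefficient at least $1$ outside $J\cup J^\perp$. So $(\gamma,\delta)\le-\varepsilon$ for some $\varepsilon>0$ independent of $\gamma$.

The roots of $W_J$ form finitely many progressions $\alpha+\mathbb Zc_\alpha\delta$ with $c_\alpha>0$. Hence boundedly many walls of $W_J$ cross $\partial\mathfrak h$. A wall of $W_J$ separating two points of $\mathfrak h$ does cross $\partial\mathfrak h$, because it also separates two points of $W_J\subseteq W\setminus\mathfrak h$. ∎

Put $\ell_J(x)=|N(x)\cap W_J|$. For irreducible affine $W_J$, Lemma 2.4 gives:

**(2.5)** If $\ell_J(x_n)\to\infty$, then every wall that lies in infinitely many $N(x_n)$ belongs to $W_J$ or to $W_{J^\perp}$.

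## 3. Stripping conjugators

Call $y$ a *core* if $\ell(sys)\ge\ell(y)$ for all $s\in S$. By induction on length, every element is a reduced product $u\cdot y_0\cdot u^{-1}$ with $y_0$ a core.

Let $\Sigma$ be the set of *small roots* of Brink and Howlett: those $\alpha>0$ for which $\mathfrak h_\alpha$ lies in no other positive half-space. It contains the simple roots and is finite by (F1). The *type* $\tau(y)$ is the triple
$$\{\alpha\in\Sigma:y\alpha<0\},\qquad\{\alpha\in\Sigma:y^{-1}\alpha<0\},\qquad\{(\alpha,\beta)\in\Sigma^2:y\alpha=\pm\beta\}.$$
There are finitely many types.

**Lemma 3.1.** The pair $(\tau(y),s)$ determines $\ell(sys)-\ell(y)$. When this difference is $2$, the pair also determines $\tau(sys)$.

*Proof.* If $y\alpha_s=\pm\alpha_s$, then $sys=y$. Otherwise
$$\ell(sys)-\ell(y)=\operatorname{sgn}(y\alpha_s)+\operatorname{sgn}(y^{-1}\alpha_s).\tag{3.2}$$

The type of $y$ determines that of $y^{-1}$. So for the second claim it suffices to show that $(\tau(y),s)$ determines $\tau(ys)$ when $ys>y$. The second component is determined because $N(ys)=N(y)\cup\{ysy^{-1}\}$.

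For the other two components, let $\alpha\in\Sigma$. If $s\alpha\in\pm\Sigma$, then $\tau(y)$ records the sign of $ys\alpha$ and which element of $\pm\Sigma$ it equals, if any.

Otherwise $s\alpha$ is positive and $\mathfrak h_{s\alpha}\subsetneq\mathfrak h_\beta$ for some $\beta>0$. Then $\mathfrak h_\alpha\subsetneq\mathfrak h_{s\beta}$, which forces $\beta=\alpha_s$. Hence $\mathfrak h_{ys\alpha}\subsetneq\mathfrak h_{y\alpha_s}$. Since $y\alpha_s>0$, the root $ys\alpha$ is positive and not small. ∎

**Proposition 3.3.** Let $C$ be a conjugacy class. Let $C_\tau(q)$ count its elements of type $\tau$, and let $K_\tau(q)$ count its cores of type $\tau$. There is a nonnegative integer matrix $T$, independent of $C$, such that
$$(C_\tau(q))_\tau=(\mathrm{Id}-q^2T)^{-1}(K_\tau(q))_\tau.$$

*Proof.* Order $S$. Each non-core $y$ is uniquely $sy's$, where $s$ is the least generator with $\ell(sys)<\ell(y)$. Let $T_{\tau\tau'}$ be the number of $s$ with these two properties:

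- conjugation by $s$ lengthens elements of type $\tau'$ and gives type $\tau$;
- $s$ is the least generator that shortens elements of type $\tau$.

This is well defined by Lemma 3.1, and $C_\tau=K_\tau+q^2\sum_{\tau'}T_{\tau\tau'}C_{\tau'}$. ∎

## 4. Where the cores lie

Call a parabolic subgroup *affine* if all its irreducible components are affine. We include the trivial subgroup.

**Theorem 4.1.** Let $w\in W$. There are finitely many cosets $A_ig_i$, with each $A_i$ an affine parabolic subgroup normalized by $w$, such that every core conjugate to $w$ equals $x^{-1}wx$ for some $x\in\bigcup_iA_ig_i$.

Let $Z(w)$ be the centralizer. Call a sequence $(x_n)$ *$w$-minimal* if there is a constant $D$ with
$$\ell(zx_n)\ge\ell(x_n)-D\qquad\text{for all }n\text{ and all }z\in Z(w).$$
By *conjugating* we mean replacing $(w,x_n)$ with $(gwg^{-1},gx_n)$ for a fixed $g$. This preserves minimality and leaves $x_n^{-1}wx_n$ unchanged.

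**Lemma 4.2.** Let $(x_n)$ be $w$-minimal and fix $K$. Only finitely many $u\in W$ satisfy both $d(u,wu)\le K$ and $|N(u)\setminus N(x_n)|\le K$ for some $n$.

*Proof.* The element $u^{-1}wu$ takes finitely many values. So $u=zf$ with $z\in Z(w)$ and $f$ in a fixed finite set. Then
$$\ell(x_n)-D\le d(z,x_n)\le\ell(f)+d(u,x_n)\le\ell(f)+\ell(x_n)-\ell(u)+2K,$$
which bounds $\ell(u)$. ∎

**Lemma 4.3.** Let $(x_n)$ be $w$-minimal. Let $(\mathfrak h_i)$ be a chain, each term of which contains both $x_n$ and $wx_n$ for all large $n$. Then $P=P(\mathfrak h)$ is affine and is normalized by $w$.

*Proof.* The chains $(\mathfrak h_i)$ and $(w^{-1}\mathfrak h_i)$ are compatible. By Lemma 2.2 and (F3), $w$ normalizes $P$.

Suppose $P$ is not affine. Then the chains $(w^k\mathfrak h_i)_i$, for $k\in\mathbb Z$, are all equivalent. Since a nonabelian subgroup of $P$ cannot commute with $P$, Lemma 2.2 also gives:

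(†) A chain with walls in $P$ that is compatible with $(\mathfrak h_i)$ is equivalent to it.

After conjugating and dropping terms, we may assume that $P=W_J$ and that each $\mathfrak h_i$ is positive with wall in $W_J$. Write $w=vv'$ with $v\in W_J$ and $v'\in W_{J^\perp}$. The element $v'$ fixes every root of $W_J$.

Let $X$ be the Davis complex of $W_J$. It is a proper CAT(0) space on which $W_J$ acts properly and cocompactly. Each half-space $\mathfrak h$ with wall in $W_J$ corresponds to a closed convex union of chambers $\overline{\mathfrak h}\subseteq X$.

*Step 1: there are $p_i\in W_J\cap\mathfrak h_i$ with $d(p_i,vp_i)$ bounded.* Choose $m\ge1$ with $v^m\in W_0$. For large $i$, the half-spaces $\mathfrak h_i$ and $v^m\mathfrak h_i$ are positive and intersect. By (F2) they are equal or strictly nested.

Suppose $g\mathfrak h_i\subsetneq\mathfrak h_i$ for some $i$ and some $g\in\{v^m,v^{-m}\}$. The chain $(g^k\mathfrak h_i)_k$ is compatible with $(\mathfrak h_j)_j$, hence equivalent to it by (†). The points $g^kp$, for a fixed $p\in W_J\cap\mathfrak h_i$, then supply the $p_j$.

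Otherwise $v^m\mathfrak h_i=\mathfrak h_i$ for all large $i$. Then $\bigcap_{k=0}^{m-1}v^k\overline{\mathfrak h_i}$ is nonempty, closed, convex and $v$-invariant. Projection onto this set is 1-Lipschitz and commutes with $v$. So $v$ moves the projection of $1$ no farther than it moves $1$. Take $p_i\in\mathfrak h_i$ to be a chamber containing that projection.

*Step 2: a ray.* Pass to a subsequence along which the segments $[1,p_i]$ converge to a ray $\rho$. By convexity of the metric, $v$ has bounded displacement on $\rho$.

Let $\mathcal R$ be the set of positive half-spaces $\mathfrak k$ with wall in $W_J$ such that $\rho\not\subseteq\overline{W\setminus\mathfrak k}$. The set $\overline{W\setminus\mathfrak k}$ is closed and convex and contains $1$. So each $\mathfrak k\in\mathcal R$ contains $p_i$ for all large $i$. Thus the members of $\mathcal R$ meet one another and meet every $\mathfrak h_j$.

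All but finitely many members of $\mathcal R$ contain some $\mathfrak h_j$. Indeed, infinitely many exceptions would include a chain by Lemma 2.1(a), contradicting (†).

*Step 3: contradiction.* Let $u_t\in W_J$ be a chamber containing $\rho(t)$. Then $\ell(u_t)\to\infty$, while $d(u_t,wu_t)\le d(u_t,vu_t)+\ell(v')$ stays bounded.

Each wall of $N(u_t)$ bounds a member of $\mathcal R$ or passes through $\rho(t)$, and boundedly many walls pass through any point. So all but boundedly many walls of $N(u_t)$ bound positive half-spaces containing some $\mathfrak h_j$. Those walls lie in $N(x_n)$ for large $n$. This contradicts Lemma 4.2. ∎

*Proof of Theorem 4.1.* For each core $y$ conjugate to $w$, choose a shortest $x$ with $x^{-1}wx=y$. There are countably many cosets of the required form. It therefore suffices to show that every sequence $(x_n)$ of chosen elements has a subsequence inside one such coset. Every such sequence is $w$-minimal.

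Consider all ways of passing to a subsequence, conjugating, and choosing $I\subseteq S$ so that, for every component $J$ of $I$:

- $W_J$ is affine and normalized by $w$;
- $\ell_J(x_n)\to\infty$.

The empty set qualifies. Make a choice with $|I|$ maximal.

Write $x_n=a_n\cdot u_n$, with $a_n\in W_I$ and $u_n$ shortest in $W_Ix_n$. If some value of $u_n$ occurs infinitely often, we are done. Suppose not. We derive a contradiction, passing to subsequences freely.

*Step 1: descent walls escape.* By Lemma 2.3 there are $s_n\in S$ with $u_ns_n<u_n$ such that the walls $t_n=u_ns_nu_n^{-1}$ are distinct. Put
$$r_n=x_ns_nx_n^{-1}=a_nt_na_n^{-1}\in N(x_n)\setminus W_I.$$
If $r_n=r$ infinitely often, then $r$ centralizes $W_I$ by (2.5). This gives $t_n=r$ infinitely often, which is false. So we may assume that the $r_n$ are distinct and lie outside $N(w)$. Let $\mathfrak k_n$ be the positive half-space bounded by $r_n$. It contains $x_n$.

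*Step 2: the core condition.* Put $y=x_n^{-1}wx_n$ and $s=s_n$. Since $r_n\notin N(w)$, the element $w$ does not interchange the two sides of $r_n$. That is, $y\alpha_s\ne-\alpha_s$.

If neither $wx_n$ nor $w^{-1}x_n$ lay in $\mathfrak k_n$, both roots $y^{\pm1}\alpha_s$ would be negative. By (3.2), $y$ would not be a core. Replacing $w$ by $w^{-1}$ if necessary, we may therefore assume that $x_n,wx_n\in\mathfrak k_n$ for all $n$.

Apply Lemma 2.1(b) to $(\mathfrak k_n)$ to get a chain $(\mathfrak h_i)$. By Lemma 4.3, $P=P(\mathfrak h)$ is affine and normalized by $w$. Drop terms so that all $\partial\mathfrak h_i$ lie in $P$.

*Step 3: $P$ is a component of $W_I$.* Each $\partial\mathfrak h_i$ lies in $N(x_n)$ for large $n$. So (2.5) gives $P\subseteq W_J\times W_{J^\perp}$ for every component $J$ of $I$. Now $P$ is infinite and irreducible, and proper parabolic subgroups of $W_J$ are finite. Hence $P=W_J$ or $P\subseteq W_{J^\perp}$.

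If the second alternative held for every $J$, conjugating by an element of $W_{I^\perp}$ would give $P=W_{J'}$ with $J'\subseteq I^\perp$. Then $I\cup J'$ would contradict maximality. So $P=W_J$ for some component $J$ of $I$.

*Step 4: contradiction.* For large $n$ we have $\mathfrak k_n\subsetneq\mathfrak h_1$. So $r_n$ does not commute with $\partial\mathfrak h_1\in W_J$. Since also $r_n\notin W_J$, we get $r_n\notin W_J\times W_{J^\perp}$. By Lemma 2.4, at most $M$ walls of $W_J$ separate $x_n$ from $wx_n$.

Let $b_n$ be the $W_J$-component of $a_n$, so that $N(b_n)=N(x_n)\cap W_J$. No wall of $W_J$ separates $b_n$ from $x_n$, and hence none separates $wb_n$ from $wx_n$. Writing $w=vv'\in W_J\times W_{J^\perp}$, we obtain
$$d(b_n,wb_n)\le M+\ell(v').$$
But $N(b_n)\subseteq N(x_n)$ and $\ell(b_n)=\ell_J(x_n)\to\infty$. This contradicts Lemma 4.2. ∎

## 5. Proof of Theorem A

Let $C$ be the class of $w$. By Proposition 3.3, it suffices to show that each $K_\tau(q)$ is rational.

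Let $\Lambda$ be the translation subgroup of one of the groups $A_i$ in Theorem 4.1. It is free abelian, has finite index in $A_i$, and is normalized by $w$. The map $\lambda\mapsto\lambda^{-1}w\lambda w^{-1}$ is an endomorphism of $\Lambda$.

Consequently the cores in $C$ are covered by finitely many sets $E_1,\dots,E_m\subseteq C$ of the form $fLf'$. Here $f,f'\in W$, and $L$ is a group of translations in a standard affine parabolic subgroup $W_I$.

Fix $E_j=fLf'$. Call a subset of $L\cong\mathbb Z^r$ *polyhedral* if it is a Boolean combination of cosets of subgroups and solution sets of integer affine inequalities.

For $g\in W$ and roots $\beta,\gamma$, the set $\{\lambda:g\lambda\beta=\gamma\}$ is empty or a coset, hence polyhedral. The set $\{\lambda:g\lambda\beta>0\}$ is also polyhedral. To see this, note that $g$ changes the signs of only finitely many roots, so we may take $g=1$. There are then two cases.

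- If $\beta$ is not a root of $W_I$, the sign of $\lambda\beta$ is constant.
- Otherwise $\lambda\beta=\beta+n(\lambda)c_\beta\delta$, with $\delta$ as in Lemma 2.4 for the relevant component and $n:L\to\mathbb Z$ a homomorphism. Positivity is then one inequality on $n(\lambda)$.

The same statements hold with $\lambda^{-1}$ in place of $\lambda$.

It follows that $\tau(f\lambda f')$ is constant on the pieces of a finite polyhedral partition of $L$. The same is true of $\ell(f\lambda f')-\ell(\lambda)$. Indeed, when we multiply by the letters of $f$ and $f'$ one at a time, each change in length is the sign of a root $g\lambda^{\pm1}\beta$.

Moreover $\ell(\lambda)=\sum_\alpha|\langle\alpha,\lambda\rangle|$, summed over the positive roots of the underlying finite root system. Finally, each $E_i$ is a coset of a subgroup of $W$, so $\{\lambda:f\lambda f'\in E_i\}$ is empty or a coset.

Being a core depends only on the type. So the cores of type $\tau$ in $E_j\setminus\bigcup_{i<j}E_i$ are parametrized by finitely many disjoint polyhedral sets, on each of which length is an affine function.

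By [ES], a polyhedral set is a finite disjoint union of sets $\lambda_0+\mathbb N\lambda_1+\dots+\mathbb N\lambda_k$ with $\lambda_1,\dots,\lambda_k$ linearly independent. Each such set contributes
$$\frac{q^{e_0}}{(1-q^{e_1})\cdots(1-q^{e_k})}\tag{5.1}$$
to $K_\tau(q)$. Here $e_1,\dots,e_k\ge1$, because balls in $W$ are finite. Thus $K_\tau(q)$ is rational. ∎

## 6. Barriers

From now on $W$ is irreducible and neither finite nor affine. It contains a nonabelian free group [dH], so it is nonamenable. Hence $\sigma_{n+1}\ge\varepsilon|B_n|$ for some $\varepsilon>0$. Also $\sigma_{n+1}\le|S|\sigma_n$. Therefore $\omega>1$, and
$$|B_{n+K}|=O(\sigma_n)\quad\text{for each fixed }K.\tag{6.1}$$

Let $c$ be a Coxeter element. Speyer [Sp] proved that $\ell(c^k)=k|S|$ for all $k\ge0$. So the powers of $c$ lie on a bi-infinite geodesic. The walls that this geodesic traverses form the disjoint union
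$$\mathcal E=\bigsqcup_{k\in\mathbb Z}N(c^k,c^{k+1}).$$

We need strongly separated walls, in the sense of Behrstock and Charney [BC], along this geodesic. Related statements appear in [CH, CG].

**Lemma 6.2.** Let $\mathfrak h$ be a positive half-space containing $c$. There is a positive power $g$ of $c$ such that $g\mathfrak h\subsetneq\mathfrak h$ and no wall crosses both $\partial\mathfrak h$ and $\partial(g\mathfrak h)$.

*Proof. Step 1: no wall has a finite $\langle c\rangle$-orbit.* This is clear for walls in $\mathcal E$. If the wall of $\beta>0$ is not in $\mathcal E$, then all $c^k\beta$ are positive. Summing a finite orbit would give a nonzero nonnegative vector fixed by $c$.

Each simple reflection changes only its own coordinate, so this vector would be fixed by all of $S$. It would thus lie in the radical of the form. By Perron–Frobenius the form would be positive semidefinite, contrary to hypothesis.

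*Step 2: a chain with parabolic subgroup $W$.* Choose $m\ge1$ with $c^m\in W_0$, and put $\mathfrak k_i=c^{mi}\mathfrak h$. We have $c^k\in\mathfrak h$ if and only if $k\ge1$. With (F2) this gives $\mathfrak k_{i+1}\subsetneq\mathfrak k_i$.

By (F3), the normalizer of $P(\mathfrak k)$ is a parabolic subgroup $uW_{J\cup J^\perp}u^{-1}$, and it contains $c^m$. Let $H\in N(c)$. For large $k$, the translates of $H$ by $c^{\pm mk}$ are not in $N(u)$. So $H$ separates $c^{-mk}u$ from $c^{mk}u$, and therefore lies in the normalizer. Since $N(c)$ generates $W$ and $W$ is irreducible, $P(\mathfrak k)=W$.

*Step 3: separation.* Let $F_i$ be the set of walls crossing both $\partial\mathfrak k_0$ and $\partial\mathfrak k_i$. Such walls cross all the intermediate walls, so the sets $F_i$ decrease. Fix $i>2N_0$ with $\mathrm{Pc}(\partial\mathfrak k_{N_0},\dots,\partial\mathfrak k_{i-N_0})=W$.

Suppose $F_i$ is infinite. Lemma 2.1(b) gives a chain, each term of which contains a half-space bounded by a wall of $F_i$. Every term then meets both sides of $\partial\mathfrak k_0$ and both sides of $\partial\mathfrak k_i$. The complements of all sufficiently late terms do so too. Thus the late walls of this chain lie in $F_i$. This contradicts (F4), since $W$ is not affine and commutes with no nonabelian subgroup of itself.

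So $F_i$ is finite. If no $F_j$ were empty, some wall would lie in all of them. Its translates by $c^{-mk}$, $k\ge0$, would all lie in $F_i$, contradicting Step 1. Hence some $F_j$ is empty, and $g=c^{mj}$ works. ∎

Fix such $\mathfrak h$ and $g$. Put $\mathfrak h_i=g^i\mathfrak h$ for $i\in\mathbb Z$, and put $p=g^3$. Then $g^k\in\mathfrak h_i$ if and only if $k>i$. Lemma 6.2 gives:

**(S)** No wall separates two points of $\mathfrak h_i$ and also separates two points outside $\mathfrak h_{i-1}$.

**Lemma 6.3.**
(a) If $a\cdot p$ and $p\cdot b$ are reduced, so is $a\cdot p\cdot b$.

(b) In that case, every $z\le apb$ satisfies $z\le ap$ or $a\le z$.

(c) The product $p\cdot b$ is reduced if $b\in\mathfrak h_1$. The product $a\cdot p$ is reduced if $a^{-1}\notin\mathfrak h_{-2}$.

*Proof.* For (a) and (b), put $x=a^{-1}$ and $y=pb$. Since $\partial\mathfrak h_0,\partial\mathfrak h_2\in N(p)$, we have $x,1\notin\mathfrak h_0$ and $p,y\in\mathfrak h_2$. By (S), the sets $N(x,1)$ and $N(p,y)$ are disjoint. This proves (a).

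The point $z'=a^{-1}z$ lies on a geodesic from $x$ to $y$. If $z'\in\mathfrak h_1$, then $N(z',y)$ misses $N(x,1)$ by (S), so $a\le z$. If $z'\notin\mathfrak h_1$, then $N(x,z')$ misses $N(p,y)$, so $z\le ap$. This proves (b).

For (c), let $b\in\mathfrak h_1$. Then $pb,g^5\in\mathfrak h_4$, while $1,p\notin\mathfrak h_3$. So $N(p)$ misses $N(g^5,pb)$. Since $N(p)\subseteq N(g^5)$, we get $N(p)\subseteq N(pb)$.

Similarly, if $a^{-1}\notin\mathfrak h_{-2}$, then $N(p)$ misses $N(a^{-1},g^{-2})$, because $1,p\in\mathfrak h_{-1}$. It also misses $N(g^{-2},1)$, and hence it misses $N(a^{-1},1)$. ∎

**Lemma 6.4.** There are reduced products $U_0=p\cdot m_0\cdot p$ and $U_1=p\cdot m_1\cdot p$ with $\ell(U_1)=\ell(U_0)+1$.

*Proof.* We first show that some wall lies outside $\mathcal E$. If $z\in\mathfrak h_0\setminus\mathfrak h_1$, then (S) gives
$$N(z,g)\cap\mathcal E\subseteq N(g^{-1},g^3).$$
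If every wall were in $\mathcal E$, the set $\mathfrak h_0\setminus\mathfrak h_1$ would be finite. Its translates under $\langle g\rangle$ cover $W$, so $W$ would be virtually cyclic. This is false.

We can therefore choose $z\in W$ and $s\in S$ with $N(z)\subseteq\mathcal E$ and $zsz^{-1}\notin\mathcal E$. For large $k$ we have $N(z)\subseteq N(p^{-k},p^k)$. Then no wall separates $z$ from both $p^{-k}$ and $p^k$, so $z$ lies on a geodesic between them. Put
$$a=p\cdot(p^kz),\qquad b=(z^{-1}p^k)\cdot p.$$
These products are reduced, and so is $U_0=a\cdot b=p^{2k+2}$.

The wall $t=asa^{-1}$ is not in $\mathcal E$, and hence not in $N(ab)$. So $\ell(asb)=\ell(tab)>\ell(ab)$. Thus $U_1=a\cdot s\cdot b$ is reduced. ∎

Applying Lemma 6.3(a) twice gives, for $i=0,1$,
$$a\cdot U_i\cdot b\text{ is reduced}\iff a\cdot p\text{ and }p\cdot b\text{ are reduced}.\tag{6.5}$$

## 7. Proof of Theorem B

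Let $U=p\cdot m\cdot p$ be either $U_0$ or $U_1$, and put $L=\ell(U)$. An *occurrence* of $U$ in $x$ is an element $u$ such that $x=u\cdot U\cdot b$ is reduced for some $b$. Let $\nu(x)$ be the number of occurrences. We write $\nu_0$ and $\nu_1$ when the choice of $U$ matters.

**Lemma 7.1.** There are constants $K_0$ and $K$ such that:

(a) any $x$ has at most $K_0$ occurrences $u$ of any given length;

(b) if $a\cdot b$ is reduced, then $\nu(a)+\nu(b)\le\nu(ab)\le\nu(a)+\nu(b)+K$.

In particular, multiplying by a generator on either side changes $\nu$ by at most $K$.

*Proof.* (a) If $u$ and $u'$ are occurrences of equal length, Lemma 6.3(b) gives $u'\le up$ or $u'=u$. So $d(u,u')\le2\ell(p)$.

(b) Occurrences in $a$ and in $b$ give distinct occurrences in $x=ab$. This proves the first inequality.

For the second, let $u'$ be any occurrence in $x$. Applying Lemma 6.3(b) to its two copies of $p$ shows that, for $z,z'\le x$,
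$$\ell(z)<\ell(u')\ \text{ and }\ \ell(z')>\ell(u')+L\quad\Longrightarrow\quad z\le u'p\le u'pm\le z'.\tag{7.2}$$
Divide the occurrences $u$ in $x$ into three groups.

- Among those with $\ell(u)+L<\ell(a)$, let $u'$ be longest. If $\ell(u)+L<\ell(u')$, then $uU\le a$ by (7.2), so $u$ is an occurrence in $a$. This group has at most $\nu(a)+(L+1)K_0$ members.
- Among those with $\ell(u)>\ell(a)$, let $u'$ be shortest. If $\ell(u)>\ell(u')+L$, then $a\le u$ by (7.2), so $a^{-1}u$ is an occurrence in $b$. This group has at most $\nu(b)+(L+1)K_0$ members.
- The remaining occurrences number at most $(L+1)K_0$.

So we may take $K=3(L+1)K_0$. ∎

### Inserting a pattern

Let $r=\partial\mathfrak h_{-2}$ and $r'=\partial\mathfrak h_1$, regarded as reflections. A reflection interchanges the two sides of its wall. So by Lemma 6.3(c) and (6.5), for any $a,b\in W$ we can choose $e\in\{1,r\}$ and $e'\in\{1,r'\}$ such that
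$$\iota(a,b)=(ae)\cdot U\cdot(e'b)$$
is reduced. By Lemma 7.1 there is a constant $K_1$ with
$$\ell(\iota(a,b))\le\ell(a)+\ell(b)+K_1,\qquad\nu(\iota(a,b))\le\nu(a)+\nu(b)+K_1.$$
The pair $(a,b)$ is determined by $\iota(a,b)$, the occurrence $ae$, and $(e,e')$.

**Lemma 7.3.**
(a) There is a constant $D$ with $\omega^n\le\sigma_n\le D\omega^n$ for all $n$.

(b) For each fixed $k$, the number of $x$ of length $n$ with $\nu(x)\le k$ is $O(\sigma_n/n)$.

Statements of this kind are known for groups with contracting elements [Ya]. We give direct proofs.

*Proof.* (a) The lower bound follows from $\sigma_{j+n}\le\sigma_j\sigma_n$ and Fekete's lemma.

By Lemma 7.1(a), the map $\iota$ has uniformly bounded fibres on pairs of given lengths $j$ and $n$. With (6.1), this gives $\sigma_j\sigma_n\le D\sigma_{j+n}$ for a constant $D$. So $\sigma_n/D$ is supermultiplicative, and the upper bound follows.

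(b) For each such $x$ and each $0\le j\le n$, choose a reduced factorization $x=a\cdot b$ with $\ell(a)=j$. Then $\iota(a,b)$ lies in $B_{n+K_1}$ and has at most $k+K_1$ occurrences. So there are at most $4(k+K_1)|B_{n+K_1}|$ pairs $(x,j)$. Now apply (6.1). ∎

### Switching patterns

For each pair $(a,b)$ with $a\cdot p$ and $p\cdot b$ reduced, draw an edge from $aU_0b$ up to $aU_1b$. By (6.5), each edge increases length by one. An element $x$ has exactly $\nu_0(x)$ edges going up and $\nu_1(x)$ edges going down. By Lemma 7.1(b), both $\nu_0$ and $\nu_1$ change along an edge by at most a constant $K_2\ge1$.

Give each edge between lengths $n$ and $n+1$ the weight $1/\nu_1(x')$, where $x'$ is its upper end. The total weight is at most $\sigma_{n+1}$. This, and the same argument downwards, give
$$\sigma_{n+1}\ge\sum_{\ell(x)=n}\frac{\nu_0(x)}{\nu_1(x)+K_2},\qquad\sigma_{n-1}\ge\sum_{\ell(x)=n}\frac{\nu_1(x)}{\nu_0(x)+K_2}.$$
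By Cauchy–Schwarz and Lemma 7.3(b),
$$\sqrt{\sigma_{n-1}\sigma_{n+1}}\ \ge\sum_{\ell(x)=n}\sqrt{\frac{\nu_0(x)}{\nu_0(x)+K_2}\cdot\frac{\nu_1(x)}{\nu_1(x)+K_2}}\ =\ (1-o(1))\,\sigma_n.\tag{7.4}$$

### The poles

The series $W(q)$ is rational with radius of convergence $1/\omega$. By Lemma 7.3(a), its poles on the circle of convergence are simple. Hence
$$\frac{\sigma_n}{\omega^n}=\phi(n)+o(1),\qquad\phi(n)=\sum_j\kappa_j\zeta_j^n,$$
where the $\kappa_j$ are nonzero, $|\zeta_j|=1$, and the numbers $(\omega\zeta_j)^{-1}$ are the distinct poles on that circle.

Choose $n_k\to\infty$ such that $\zeta_j^{n_k}\to1$ for all $j$. Then for every $n\in\mathbb Z$,
$$\phi(n)=\lim_{k\to\infty}\sigma_{n+n_k}/\omega^{n+n_k}.$$
So $1\le\phi(n)\le D$, and (7.4) gives $\phi(n-1)\phi(n+1)\ge\phi(n)^2$.

Thus $\log\phi$ is a bounded convex function on $\mathbb Z$, and is therefore constant. It follows that $\sigma_n\sim\kappa\omega^n$ and that $1/\omega$ is the only pole on the circle.

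By Fatou's lemma on rational series with integer coefficients, $W(q)=P(q)/Q(q)$ with $P,Q\in\mathbb Z[q]$ coprime and $Q(0)=1$. So $\omega$ is an algebraic integer, and each of its conjugates is the reciprocal of a pole. Hence $\omega$ is a Perron number.

Finally, the series of an arbitrary Coxeter system is the product of the series of its irreducible components. Finite and affine components have polynomial growth. If the group has exponential growth, its growth rate therefore equals that of a component of the kind just treated. ∎

## 8. Proof of Theorem C

*Upper bound.* By (5.1), the number of cores of length $j$ in $C$ is $O((j+1)^R)$ for some $R$. Every element of $C$ is a reduced product $u\cdot y_0\cdot u^{-1}$ with $y_0$ a core. Since $\omega>1$, Lemma 7.3(a) gives
$$|C\cap B_n|=O\Big(\sum_{j\le n}(j+1)^R\,\omega^{(n-j)/2}\Big)=O(\omega^{n/2}).$$

*Lower bound.* Put $\mathfrak h^-=W\setminus\mathfrak h_{-2}$ and $\mathfrak h^+=\mathfrak h_4$. Let $x^\pm\in\mathfrak h^\pm$. By Lemma 6.3(a) and (c), some geodesic from $x^-$ to $x^+$ passes through $1$ and then through $p$. By Lemma 6.3(b), every $z$ on any geodesic from $x^-$ to $x^+$ satisfies
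$$\ell(z)\le|d(x^-,z)-d(x^-,1)|+2\ell(p).\tag{8.1}$$

Every nontrivial conjugacy class of $W$ is infinite [Qi, Theorem 1.4]. Fix $w\in C$, put $l=\ell(w)$, and choose $y\in C$ with $\ell(y)>l+2\ell(p)$. Let
$$\mathcal O=\{o\in W:yo=ow\}.$$
This is a single orbit of $Z(y)$ under left multiplication.

We claim that $\mathcal O$ misses $\mathfrak h_{4+l}$ or is contained in $\mathfrak h_{-2-l}$. Otherwise there are $o^\pm\in\mathcal O$ with $o^+\in\mathfrak h_{4+l}$ and $o^-\notin\mathfrak h_{-2-l}$. Then both $o^\pm$ and $yo^\pm=o^\pm w$ lie in $\mathfrak h^\pm$. Since $1$ lies on a geodesic from $o^-$ to $o^+$, the point $y$ lies on a geodesic from $yo^-$ to $yo^+$. Now (8.1) gives
$$\ell(y)\le|\ell(o^-)-\ell(o^-w)|+2\ell(p)\le l+2\ell(p),$$
a contradiction.

So for some $i$, the set $\mathcal O$ lies in one of the two half-spaces $g^i\mathfrak h^\pm$. Let $\mathfrak k$ be the other one. For all $o\in\mathcal O$ and $x\in\mathfrak k$,
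$$d(o,x)=d(o,g^i)+d(g^i,x).$$
Therefore the finite nonempty set $F$ of points of $\mathcal O$ nearest to $x$ is the same for every $x\in\mathfrak k$.

If $z\in Z(y)$ and both $x$ and $zx$ lie in $\mathfrak k$, then $zF=F$. At most $|F|$ elements $z$ satisfy this. So the map $x\mapsto x^{-1}yx$ is at most $|F|$-to-one on $\mathfrak k$.

Finally, $W=\mathfrak k\cup t\mathfrak k$, where $t$ is the reflection $\partial\mathfrak k$. Hence
$$|C\cap B_{2n+\ell(y)}|\ \ge\ \frac{|\mathfrak k\cap B_n|}{|F|}\ \ge\ \frac{|B_{n-\ell(t)}|}{2|F|}\ \ge\ \frac{\omega^{\,n-\ell(t)}}{2|F|}$$
for all $n\ge\ell(t)$. ∎
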